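\documentclass[leqno,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathtools,hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks
\let\pa=\partial
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\T{\mathbb T}
\def\cL{\mathcal L}
\def\cN{\mathcal N}
\def\cE{\mathcal E}
\def\cM{\mathcal M}
\def\hp{{H^1_k}}
\def\hm{{H^{-1}_k}}
\def\ini{{\rm in}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

\title[Nonlinear stability of 2D Poiseuille flow]{Nonlinear asymptotic stability of 2D Poiseuille flow between no-slip walls: the threshold $1/2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study plane Poiseuille flow in a periodic channel with no-slip walls and small viscosity $\nu$. We prove that perturbations of size $\epsilon_0\nu^{1/2}$ in $H^2$ decay, with enhanced dissipation and integrated inviscid damping. Thus the transition threshold is at most $\frac12$, as for Couette flow, although the shear vanishes on the center line. The same holds for Navier-slip walls. The exponents known before were $\frac23$ for no-slip and $\frac58$ for Navier-slip walls. Smallness is needed only for the vorticity in $H^s_xL^2_y$, $\frac12<s\le1$, and in this norm our estimate fails for every exponent below $\frac12$. The proof uses a resolvent estimate weighted by the local shear. We convert it into an energy functional that almost commutes with transport along the center line.
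\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Let $\T=\R/2\pi\Z$ and $I=(-1,1)$. In the channel $\Omega=\T\times I$, the velocity $V$ and the pressure $P$ of an incompressible fluid with viscosity $\nu$ obey
\begin{equation}\label{NS}
\left\{\begin{aligned}
&\pa_tV-\nu\Delta V+V\cdot\nabla V+\nabla P=0,\qquad \operatorname{div}V=0,\\
&V|_{y=\pm1}=0.
\end{aligned}\right.
\end{equation}
A constant pressure gradient drives the steady solution
\[
V^\star=(1-y^2,0),\qquad P^\star=-2\nu x,
\]
called plane Poiseuille flow. It is linearly unstable to waves whose length tends to infinity as $\nu\to0$ \cite{GGN}. For a fixed period and small $\nu$ it is linearly stable. The transition threshold problem \cite{BGM} then asks for the least $\beta$ such that perturbations of size $\epsilon_0\nu^\beta$, in a given norm, stay small and decay.

For Couette flow between no-slip walls, Chen, Li, Wei and Zhang \cite{CLWZ} proved $\beta\le\frac12$ in $H^2$; see \cite{LSZ} for monotone profiles. The shear of Poiseuille flow vanishes at $y=0$, and the known exponents are larger.
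\begin{itemize}
\item On $\T\times\R$, Coti Zelati, Elgindi and Widmayer \cite{CEW} obtained $\frac34+$, and Del Zotto \cite{DZ} obtained $\frac23+$.
\item With Navier-slip walls, Ding and Lin \cite{DL1,DL2} obtained $\frac34$ and then $\frac23$.
\item The exponent $\frac58$ was reached recently by N.~Zhang \cite{NZ}, using a dilation multiplier, and by X.~Chen \cite{XC}, for Navier-slip walls and an even initial mean flow. In \cite{NZ} the exponent $\frac12$ is put forward as a natural conjecture, with the remark that $\frac13$ may also be attainable.
\item With no-slip walls, the best exponent we know of is $\frac23$ in $H^4$. It is due to Chen, Li, Shen and Zhang \cite{CLSZ}, who treat general symmetric concave profiles.
\end{itemize}
Here we prove $\beta\le\frac12$ for Poiseuille flow with either kind of wall.

\subsection{Derivation of the perturbation equation}
Let $u=(u^1,u^2)=V-V^\star$, with $P-P^\star$ periodic in $x$, and let $\omega=\pa_yu^1-\pa_xu^2$. Besides the no-slip condition $u|_{y=\pm1}=0$, we also treat the Navier-slip condition on the perturbation,
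\begin{equation}\label{slip}
u^2|_{y=\pm1}=\omega|_{y=\pm1}=0.
\end{equation}
Write $f=\sum_k\hat f_k(y)e^{ikx}$ and $f_{\neq}=f-\hat f_0$. Let $\Delta_k=\pa_y^2-k^2$, and let $\Delta_k^{-1}$ be its Dirichlet inverse on $I$. For $k\ne0$ we have $\hat u_k=(\pa_y,-ik)\Delta_k^{-1}\hat\omega_k$, and the equations become
\begin{subequations}
\begin{gather}
\label{eqk}\pa_t\hat\omega_k+\cL_k\hat\omega_k=-\sum_{l+m=k}\big(ik\,\hat u^1_l\hat\omega_m+\pa_y(\hat u^2_l\hat\omega_m)\big),\\
\label{eq0}\pa_t\hat u^1_0-\nu\pa_y^2\hat u^1_0=-\sum_{l\neq0}\hat u^2_l\hat\omega_{-l},\qquad \hat\omega_0=\pa_y\hat u_0^1,\quad\hat u^2_0=0,
\end{gather}
\end{subequations}
where
\[
\cL_kw=-\nu\Delta_kw+ik\big((1-y^2)w+2\Delta_k^{-1}w\big).
\]

\subsection{Key ideas}
Our starting point is the work of T.~Li, P.~Zhang and Y.~Zhang \cite{LZZ} on Taylor--Couette flow outside a disk, where the shear degenerates at infinity. They recover the exponent $\frac12$ of the nondegenerate case by weighted resolvent estimates. Their damping norm is, in effect, the velocity times the wave number times the square root of the local shear. Slowly varying weights are inserted by conjugation, and the commutators are absorbed. We apply this idea at a critical point of the profile. With
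\[
S_k(y)=|y|+|k|^{-1},\qquad\nabla_k=(\pa_y,k),
\]
we use the norms
\begin{equation}\label{norms}
\|w\|_{Z_k}=|k|\,\big\|S_k^{1/2}\nabla_k\Delta_k^{-1}w\big\|_{L^2},\qquad
\|w\|_{X_k}^2=\nu\|\nabla_kw\|_{L^2}^2+\|w\|_{Z_k}^2.
\end{equation}
The proof has three parts.
\begin{itemize}
\item[(1)] With Dirichlet conditions on $w$, the resolvent of $\cL_k$ is bounded from $X_k^*$ to $X_k$ on the imaginary axis, uniformly in $\nu$ and $k$.
\item[(2)] One nonlinear term cannot be treated as a force, namely transport by the center line velocity $u^1(t,x,0)$. At amplitude $\epsilon$ it has size $\epsilon|k|$, while the damping rate is $(\nu|k|)^{1/2}+\nu k^2$. At $|k|\approx\nu^{-1/3}$ this would require $\epsilon\ll\nu^{2/3}$. We therefore convert (1) into an energy $\langle N_kw,w\rangle$, where the operator $N_k$ is Lipschitz in $\log|k|$. In this energy the transport term cancels up to a commutator.
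\item[(3)] The no-slip condition is restored by a boundary layer, which we bound pointwise by the slip velocity of the interior flow.
\end{itemize}
The conversion in (2) is the storage function construction of control theory, which underlies the Kalman--Yakubovich--Popov lemma; see Willems \cite{Wi}. Explicit operators with a similar purpose appear in \cite{BHIW} for Couette flow and in \cite{NZ}. The splitting in (3), and the use of Hardy's inequality against the layer, follow \cite{CLWZ}.

\subsection{Main theorems}
\begin{theorem}\label{thm1}
Let $\frac12<s\le1$. There are $\nu_0,\epsilon_0,c_0,C>0$, depending only on $s$, with the following property. Let $0<\nu\le\nu_0$, and let $u_\ini\in H^2(\Omega)$ be divergence free and vanish at $y=\pm1$. Assume that
\begin{equation}\label{small}
\|\omega_\ini\|_{L^2(\Omega)}+\cM\le\epsilon_0\nu^{1/2},\qquad\text{where}\quad\cM=\big\||\pa_x|^s\omega_\ini\big\|_{L^2(\Omega)}.
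\end{equation}
Then the solution of \eqref{NS} with initial value $V^\star+u_\ini$ satisfies, for all $t\ge0$,
\begin{subequations}\label{main}
\begin{gather}
\label{maina}\|u_{\neq}(t)\|_{L^\infty(\Omega)}+\big\|(1-|y|)|\pa_x|^s\omega(t)\big\|_{L^2(\Omega)}\le Ce^{-c_0\nu^{1/2}t}\cM,\\
\label{mainb}\sum_{k\ne0}|k|^{2s+2}\int_0^\infty e^{2c_0\nu^{1/2}t'}\big\|S_k^{1/2}\hat u_k(t')\big\|_{L^2(I)}^2\,dt'\le C\cM^2,\\
\label{mainc}\|\hat\omega_0(t)\|_{L^2(I)}\le e^{-\nu t}\big(\|\hat\omega_0(0)\|_{L^2(I)}+C\nu^{-1/2}\cM^2\big).
\end{gather}
\end{subequations}
The same holds if the datum and the solution satisfy \eqref{slip} instead of the no-slip condition. In that case the factor $1-|y|$ in \eqref{maina} can be omitted.
\end{theorem}

The power of $\nu$ in \eqref{small} cannot be lowered.

\begin{theorem}\label{thm2}
There is $c>0$ such that the following holds for either boundary condition, for all small $\nu$ and all $\epsilon\in[\nu^{1/2},1]$. There is a smooth datum with $\|\omega_\ini\|_{L^2(\Omega)}+\cM\le\epsilon$ and $\cM>0$ whose solution satisfies
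\[
\sup_{0\le t\le1}\big\|(1-|y|)\omega_{\neq}(t)\big\|_{L^2(\Omega)}\ge c\,\epsilon\nu^{-1/2}\cM.
\]
\end{theorem}

Some comments follow.

\noindent(a) \textbf{Transition threshold.} Condition \eqref{small} holds if $\|u_\ini\|_{H^2}\le c\nu^{1/2}$. This is the exponent and the space obtained for Couette flow in \cite{CLWZ}. There is no logarithmic loss and no symmetry assumption.

\noindent(b) \textbf{The meaning of optimality.} Theorem \ref{thm2} shows that \eqref{maina} fails, with any uniform constant, on balls of radius $\epsilon\gg\nu^{1/2}$ in the norm of \eqref{small}. It does not show that larger perturbations leave the laminar regime. It also does not exclude a smaller exponent for data that are small in a stronger norm. For Couette flow, a stronger instability at such low regularity was proved by Li, Masmoudi and Zhao \cite{LMZ}.

\noindent(c) \textbf{Quoted results.} Apart from the classical theory of strong solutions and standard analysis, we use one known fact about the Airy function. It is stated as Lemma \ref{wasow}.

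\smallskip
The paper is arranged as follows.
\begin{itemize}
\item Section \ref{S2} collects the properties of the norms \eqref{norms}.
\item Section \ref{S3} proves the resolvent estimate, and Section \ref{S4} constructs $N_k$.
\item Section \ref{S5} treats the boundary layer, using a kernel bound from Appendix \ref{SA}.
\item Section \ref{S6} proves the two theorems.
\end{itemize}

\subsection{Notations}
The norm and inner product of $L^2(I)$ are $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$. The bracket also denotes duality. We put $\|\varphi\|_\hp=\|\nabla_k\varphi\|$, and $\|\cdot\|_\hm$ is the dual norm over $H^1_0(I)$. Thus $\|w\|_\hm=\|\Delta_k^{-1}w\|_\hp$. The space $X_k$ is $H^1_0(I)$ with the norm in \eqref{norms}, and $X_k^*$ is $H^{-1}(I)$ with the dual norm. We write $L^p_T=L^p(0,T)$ and $d=1-|y|$. Constants in $\lesssim$ and $\approx$ depend at most on $s$. For $\varphi\in H^1_0(I)$ we often use
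\begin{equation}\label{elem}
|k|^{1/2}\|\varphi\|_{L^\infty}+\|\varphi/d\|\lesssim\|\varphi\|_\hp,
\qquad\text{so that}\qquad
\|F\|_\hm\lesssim\min\big(|k|^{-1/2}\|F\|_{L^1},\|dF\|\big).
\end{equation}
In Sections \ref{S2}--\ref{S5}, $k\ge1$ is a real number. Negative $k$ are covered by complex conjugation.

\section{Fundamental weighted estimates}\label{S2}

\begin{lemma}\label{ell}
Let $\Lambda>0$ be Lipschitz with $|\Lambda'|\le\frac k2\Lambda$. If $\psi\in H^1_0(I)$ and $w=\Delta_k\psi$, then
\[
\|\Lambda\nabla_k\psi\|\approx\|\Lambda\psi\|_\hp\approx\|\Lambda w\|_\hm.
\]
In particular, $\|w\|_{Z_k}\approx k\|S_k^{1/2}w\|_\hm$.
\end{lemma}
\begin{proof}
The first equivalence follows from $\|\Lambda'\psi\|\le\frac12\|k\Lambda\psi\|$. The identity $\langle\Lambda w,\varphi\rangle=-\langle\nabla_k\psi,\nabla_k(\Lambda\varphi)\rangle$ gives $\|\Lambda w\|_\hm\lesssim\|\Lambda\nabla_k\psi\|$. The converse follows from
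\[
-\Re\langle\Lambda w,\Lambda\psi\rangle\ge\|\Lambda\nabla_k\psi\|^2-k\|\Lambda\psi'\|\|\Lambda\psi\|\ge\tfrac12\|\Lambda\nabla_k\psi\|^2.
\]
The weights $S_k^{\pm1/2}$ satisfy the hypothesis.
\end{proof}

\begin{lemma}\label{basic}
\begin{itemize}
\item[(i)] For $w\in H^1_0(I)$,
\begin{equation}\label{interp}
k^{1/2}\|w\|_\hm\le\|w\|_{Z_k}\le\sqrt2\,k\|w\|_\hm,\qquad
(\nu k)^{1/2}\|w\|^2\le\nu^{1/2}\|w\|_\hp\|w\|_{Z_k}\le\|w\|_{X_k}^2.
\end{equation}
The first chain holds for all $w\in H^{-1}(I)$.
\item[(ii)] If $|\chi|+k^{-1}|\chi'|\lesssim1$, multiplication by $\chi$ is uniformly bounded on $\hp$, $\hm$ and $X_k$. If $m\ge1$ and $\frac12\le m/k\le2$, then $\|\cdot\|_{X_m}\approx\|\cdot\|_{X_k}$.
\item[(iii)] We have $\|F\|_{X_k^*}\le\nu^{-1/2}\|F\|_\hm$, and $\|F\|_{X_k^*}\le k^{-1/2}\|F\|_\hp$ if $F\in H^1_0(I)$. Every $F\in X_k^*$ splits as $F_1+F_2$, with $F_2\in H^1_0(I)$ and
\[
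\nu^{-1/2}\|F_1\|_\hm+k^{-1}\|S_k^{-1/2}\nabla_kF_2\|\lesssim\|F\|_{X_k^*}.
\]
\end{itemize}
\end{lemma}
\begin{proof}
Part (i) follows from $k^{-1}\le S_k\le2$ and $\|w\|^2\le\|w\|_\hp\|w\|_\hm$. Part (ii) follows from the product rule, duality and Lemma \ref{ell}. The first two bounds in (iii) are dual to $\nu^{1/2}\|w\|_\hp\le\|w\|_{X_k}$ and $k^{1/2}\|w\|_\hm\le\|w\|_{X_k}$.

For the splitting, embed $X_k$ into $H^1_0\times H^{-1}$ by $w\mapsto(\nu^{1/2}w,kS_k^{1/2}w)$. By Lemma \ref{ell} and the Hahn--Banach theorem, $F=\nu^{1/2}G_1+kS_k^{1/2}G_2$, with $G_2\in H^1_0$ and $\|G_1\|_\hm+\|G_2\|_\hp\lesssim\|F\|_{X_k^*}$.
\end{proof}

\section{Resolvent estimates with the local shear weight}\label{S3}

We regard $\cL_k$ as an operator from $H^1_0(I)$ to $H^{-1}(I)$. Since $\Delta_k^{-1}$ is symmetric,
\begin{equation}\label{accr}
\Re\langle\cL_kw,w\rangle=\nu\|w\|_\hp^2.
\end{equation}

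\begin{proposition}\label{res}
For $\nu>0$, $k\ge1$, $\tau\in\R$ and $w\in H^1_0(I)$,
\[
\|w\|_{X_k}\lesssim\|(i\tau+\cL_k)w\|_{X_k^*}.
\]
\end{proposition}
\begin{proof}
Let $F=(i\tau+\cL_k)w$ and $\lambda=1+\tau/k$. Then $ikf=-F-\nu\Delta_kw$, with $f$ as in Proposition \ref{ray} below. That proposition gives $\|w\|_{X_k}\lesssim\nu^{1/2}\|w\|_\hp+\|F\|_{X_k^*}$. By \eqref{accr}, $\nu\|w\|_\hp^2\le\|F\|_{X_k^*}\|w\|_{X_k}$, and the claim follows.
\end{proof}

\begin{proposition}\label{ray}
Let $\lambda\in\R$, $q=y^2-\lambda$, $w\in H^1_0(I)$, $\psi=\Delta_k^{-1}w$ and $f=qw-2\psi$. Then
\[
\|w\|_{X_k}\lesssim\cN:=\nu^{1/2}\|w\|_\hp+k\|f\|_{X_k^*}.
\]
\end{proposition}
\begin{proof}
Put $E=\|w\|_{X_k}$. It is enough to prove $\|w\|_{Z_k}^2\lesssim\cN E+\cN^2$. Pairing $f$ with $w$ gives
\begin{equation}\label{testw}
\Big|\int_Iq|w|^2dy+2\|\psi\|_\hp^2\Big|\le k^{-1}\cN E.
\end{equation}
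Recall that $k\|\psi\|_\hp\le\|w\|$. If $\lambda\ge4$, then $q\le-3$, so $\|w\|_{Z_k}^2\le2\|w\|^2\le2\cN E$. From now on $\lambda<4$. Set
\[
y_0=\sqrt{\max(\lambda,0)},\qquad S_*=y_0+k^{-1},\qquad
\Lambda=\min\big(1,(2S_*/|y|)^{1/2}\big),\qquad Z_*=kS_*^{1/2}\|\Lambda\nabla_k\psi\|.
\]
The weight $\Lambda$ varies slowly: $|\Lambda'|\le\frac k4\Lambda$.

\smallskip\noindent\textbf{Step 1.} Reduction to $Z_*$.

Take a cutoff $\chi$ with $\chi=0$ for $|y|\le2S_*$, $\chi=1$ for $|y|\ge3S_*$, and $|\chi'|\lesssim S_*^{-1}\le k$. On its support, $q\ge\frac34y^2$ and $S_k\le ky^2$. We pair $f$ with $\chi^2w$ and use
\[
-\Re\langle\psi,\chi^2w\rangle=\|\chi\psi\|_\hp^2-\|\chi'\psi\|^2.
\]
With Lemmas \ref{ell} and \ref{basic}(ii), this gives
\[
\|\chi w\|_{Z_k}^2\lesssim\|S_k^{1/2}\chi w\|^2\le k\|y\chi w\|^2\lesssim\cN E+k\|\chi'\psi\|^2\lesssim\cN E+Z_*^2.
\]
The same lemmas give $\|(1-\chi)w\|_{Z_k}\lesssim kS_*^{1/2}\|\Lambda w\|_\hm\approx Z_*$. It remains to prove
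\begin{equation}\label{goal}
Z_*^2\lesssim\cN E+\cN^2.
\end{equation}

\noindent\textbf{Step 2.} The viscous range.

If $\lambda\le0$, \eqref{goal} follows from \eqref{testw}. For $\lambda>0$ let
\[
\rho=\min(y_0,k^{-1}),\qquad\delta=\Big(\frac\nu{ky_0}\Big)^{1/3}.
\]
Let $\eta\in(0,\frac14)$ be an absolute constant, to be fixed in Step 4. Suppose that $\delta\ge\eta\rho$.

If $ky_0\le1$, then $ky_0^2\le\eta^{-3/2}(\nu k)^{1/2}$. By \eqref{testw} and \eqref{interp},
\[
Z_*^2\le2k\|\psi\|_\hp^2\le\cN E+ky_0^2\|w\|^2\le(1+\eta^{-3/2})\cN E.
\]
If $ky_0\ge1$, then $y_0\le\eta^{-3}\nu k^2$, and $Z_*^2\le2y_0\|w\|^2\le2\eta^{-3}\cN^2$.

So we assume $\delta<\eta\rho$. The constants below do not depend on $\eta$.

\smallskip\noindent\textbf{Step 3.} The critical layers.

Split $f=f_1+f_2$ as in Lemma \ref{basic}(iii), and put
\[
W=\Lambda w,\qquad\Phi=\Lambda\big(\psi+\tfrac12f_2\big),\qquad n=S_*^{1/2}\cN.
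\]
We have $\nu=ky_0\delta^3$, $y_0/k\le\rho S_*$ and $\Lambda^2S_k\le3S_*$. Therefore
\begin{gather}
\label{conj}qW=2\Phi+\Lambda f_1\quad\text{in }I,\\
\label{data}y_0\delta^{3/2}\|W'\|+\delta^{-3/2}\|\Lambda f_1\|_\hm\lesssim\rho^{1/2}n,\qquad\|\Lambda\nabla_kf_2\|\lesssim n.
\end{gather}
In the rest of the proof, elements of $H^1_0(I)$ are extended by zero and integrals are over $\R$. For $\varphi\in H^1(\R)$ let
\[
\|\varphi\|_Y=\|\varphi\|_\hp+\rho^{-1/2}\sup_{|y|\le2y_0}|\varphi|,\qquad\text{and put}\quad n_1=n+\eta^{1/2}\|\Phi\|_Y.
\]
Note that $\|\varphi\|_Y\approx\|\varphi\|_\hp$ if $ky_0\ge1$ or if $\varphi(y_0)=0$. Moreover,
\[
\Big\|\frac\varphi{|y|+y_0}\Big\|\lesssim\frac\rho{y_0}\|\varphi\|_Y.
\]
This is immediate for $ky_0\ge1$, and follows from Hardy's inequality for $\varphi-\varphi(0)$ if $ky_0\le1$. Write $\xi=\big||y|-y_0\big|$, so that $|q|=\xi(|y|+y_0)$. Hardy's inequality at $\pm y_0$ then gives
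\begin{equation}\label{hardy}
\int\frac{|h\varphi|}{|q|}\,dy\lesssim\frac\rho{y_0}\|h'\|\|\varphi\|_Y\qquad\text{if }h\in H^1(\R),\ h(\pm y_0)=0.
\end{equation}

We claim that
\begin{equation}\label{layer}
\sup_{\xi\le\delta}\big(|\Phi|+y_0\delta|W|\big)\lesssim\rho^{1/2}n_1.
\end{equation}
Consider the layer $|y-y_0|\le\delta$; the other one is symmetric. Let $\gamma=y_0\delta$. The oscillations of $\Phi$ and $\gamma W$ on this layer are $O(\rho^{1/2}n_1)$, by the Cauchy--Schwarz inequality and \eqref{data}. If $y_0+\delta\ge1$, both functions vanish somewhere in the layer, and \eqref{layer} follows.

Otherwise, for $\theta_0\in C_c^\infty(-1,1)$, we test \eqref{conj} with $\theta=2y\gamma^{-1}\theta_0(q/\gamma)\mathbf 1_{y>0}$. This function is supported in the layer, with $\|\theta\|_{L^1}\lesssim1$ and $\|\theta\|_\hp\lesssim\delta^{-3/2}$. We obtain
\[
\Big|\gamma W(y_0)\int z\theta_0(z)\,dz-2\Phi(y_0)\int\theta_0(z)\,dz\Big|\lesssim\rho^{1/2}n_1.
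\]
One even and one odd choice of $\theta_0$ prove \eqref{layer}.

Next we remove the values of $\Phi$ at $\pm y_0$. Let $e_\pm=(1-2|y\mp y_0|/\rho)_+$ and
\[
\Phi_s=\Phi(y_0)e_++\Phi(-y_0)e_-,\qquad\Phi_r=\Phi-\Phi_s.
\]
Then $\Phi_r(\pm y_0)=0$ and $\|\Phi_s\|_Y\lesssim n_1$. We claim that
\begin{equation}\label{div}
\Big|\langle W,\varphi\rangle-2\int\frac{\Phi_r\bar\varphi}q\,dy\Big|\lesssim\frac\rho{y_0}\,n_1\|\varphi\|_Y\qquad\text{for }\varphi\in H^1_0(I).
\end{equation}
Take an even $\chi_0\in C_c^\infty(-1,1)$ equal to $1$ on $[-\frac12,\frac12]$. Put $r=\chi_0(q/\gamma)$ and $p=(1-r)/q$. By \eqref{conj},
\[
W-\frac{2\Phi_r}q=rW-\frac{2r\Phi_r}q+p\Lambda f_1+2p\Phi_s\quad\text{in }I.
\]
We pair the four terms with $\varphi$.

The first two are supported in $\{\xi\le\delta\}$, where $|\varphi|\le\rho^{1/2}\|\varphi\|_Y$. By \eqref{layer} and $|\Phi_r|\le\xi^{1/2}\|\Phi_r'\|$, their $L^1$ norms are at most
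\[
Cy_0^{-1}\big(\rho^{1/2}n_1+\delta^{1/2}\|\Phi_r'\|\big)\lesssim y_0^{-1}\rho^{1/2}n_1.
\]

For the third term, on the support of $p$ we have $\xi\gtrsim\delta$, $|p|\lesssim(y_0\xi)^{-1}$ and $|p'|\lesssim y_0^{-1}\xi^{-2}$. Also $|\varphi|\le(\rho^{1/2}+\xi^{1/2})\|\varphi\|_Y$. Hence $\|p\varphi\|_\hp\lesssim y_0^{-1}\rho^{1/2}\delta^{-3/2}\|\varphi\|_Y$, and \eqref{data} applies.

For the fourth term, let $\tilde e=(y/y_0)\mathbf 1_{\{y>0,\ |q|\le y_0\rho/2\}}$. Since $p$ is an odd function of $q$, we have $\int p\tilde e\,dy=0$. Both $e_+$ and $\tilde e$ are supported in $\{\xi\le\rho/2\}$, and $|e_+-\tilde e|\lesssim\xi/\rho$. Thus $|\int pe_+dy|\lesssim y_0^{-1}$, and
\[
\Big|\int pe_+\bar\varphi\,dy\Big|\lesssim y_0^{-1}|\varphi(y_0)|+y_0^{-1}\rho^{1/2}\|\varphi'\|\lesssim y_0^{-1}\rho^{1/2}\|\varphi\|_Y.
\]
The same holds for $e_-$. Together with \eqref{layer}, this proves \eqref{div}.

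\smallskip\noindent\textbf{Step 4.} Positivity of the Rayleigh form.

Let $\mu=\Lambda'/\Lambda$. It satisfies $|\mu|\le k/4$ and vanishes for $|y|<2S_*$. For $h,\varphi\in H^1(\R)$ with $h(\pm y_0)=0$, define
\[
Q(h,\varphi)=\int\Big((h'-\mu h)(\bar\varphi'+\mu\bar\varphi)+k^2h\bar\varphi+\frac{2h\bar\varphi}q\Big)dy.
\]
By \eqref{hardy}, $|Q(h,\varphi)|\lesssim\|h\|_\hp\|\varphi\|_Y$. We insert $\psi=\Lambda^{-1}\Phi-\frac12f_2$ into $\langle W,\varphi\rangle=-\langle\nabla_k\psi,\nabla_k(\Lambda\varphi)\rangle$. By \eqref{data}, \eqref{div} and the bound on $\Phi_s$,
\begin{equation}\label{Qb}
|Q(\Phi_r,\varphi)|\lesssim n_1\|\varphi\|_Y\qquad\text{for }\varphi\in H^1_0(I).
\end{equation}
The choice $\varphi=\Phi=\Phi_r+\Phi_s$ gives
\[
\Re Q(\Phi_r,\Phi_r)\lesssim J^2:=n_1\big(\|\Phi\|_Y+n_1\big).
\]

Let $h_1=(y_0^2-y^2)_+$, and write $\Phi_r=\alpha h_1+h$ with $\int h'h_1'\,dy=0$. On $(-y_0,y_0)$ we expand $\Phi_r'$ in the Legendre polynomials $P_j(y/y_0)$, $j\ge1$. Their primitives $h_j$ vanishing at $\pm y_0$ satisfy $-h_j''=j(j+1)h_j/|q|$. So the form $\int_{-y_0}^{y_0}(|\varphi'|^2+2|\varphi|^2/q)\,dy$ is diagonal in this basis, with eigenvalues $1-\frac2{j(j+1)}$ relative to $\|\varphi'\|^2$. Since $q>0$ for $|y|>y_0$, it follows that
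\[
\tfrac23\|h'\|^2+\tfrac{15}{16}k^2\|\Phi_r\|^2\le\Re Q(\Phi_r,\Phi_r)\lesssim J^2.
\]

It remains to bound $\|\alpha h_1'\|\approx|\alpha|y_0^{3/2}$. If $ky_0\ge\frac12$, Poincar\'e's inequality for $h$ on $(-y_0,y_0)$ gives
\[
\|\alpha h_1'\|\lesssim y_0^{-1}\|\alpha h_1\|\lesssim k\|\Phi_r\|+\|h'\|\lesssim J.
\]
If $ky_0\le\frac12$, the same inequality gives $\|h\|_\hp\lesssim J$. In this case $e_+\in H^1_0(I)$ and $\|e_+\|_Y\lesssim y_0^{-1/2}$. An integration by parts shows that
\[
Q(h_1,e_+)=-2y_0+k^2\int h_1e_+\,dy\le-y_0.
\]
So \eqref{Qb} with $\varphi=e_+$ yields $|\alpha|y_0\lesssim y_0^{-1/2}J$.

In both cases $\|\Phi\|_Y\lesssim\|\Phi_r\|_\hp+n_1\lesssim J$. Hence $\|\Phi\|_Y\lesssim n_1=n+\eta^{1/2}\|\Phi\|_Y$. We fix $\eta$ small and conclude that $\|\Phi\|_Y+n_1\lesssim n$.

\smallskip\noindent\textbf{Step 5.} Proof of \eqref{goal}.

If $ky_0\le1$, then $\|\Lambda\nabla_k\psi\|\lesssim\|\Phi\|_\hp+\|\Lambda\nabla_kf_2\|\lesssim n$. If $ky_0\ge1$, then \eqref{hardy} and \eqref{div} give $\|\Lambda\nabla_k\psi\|\approx\|W\|_\hm\lesssim n/(ky_0)$. In either case $\|\Lambda\nabla_k\psi\|\lesssim n/(kS_*)$, which means $Z_*\lesssim\cN$.
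\end{proof}

\section{Space-time estimates and an energy for the nonzero modes}\label{S4}

The aim of this section is the following result.

\begin{proposition}\label{N}
For $\nu>0$ and $k\ge1$ there are self-adjoint operators $N_k$ on $L^2(I)$, bounded on $H^1_0(I)$, such that
\begin{subequations}
\begin{gather}
\label{Na}\tfrac12\le N_k\le C,\qquad\|N_k-N_m\|_{L^2\to L^2}\le C\frac{|k-m|}{\min(k,m)},\\
\label{Nb}\Re\langle\cL_kw,N_kw\rangle\ge c\big(\|w\|_{X_k}^2+\|N_kw\|_{X_k}^2\big)\qquad\text{for }w\in H^1_0(I).
\end{gather}
\end{subequations}
Here $c,C>0$ are absolute constants.
\end{proposition}

We need no uniform bound for the norm of $N_k$ on $H^1_0(I)$, because the last term in \eqref{Nb} takes its place. We begin with a space-time estimate. Its homogeneous part is obtained by the duality argument of Kato's theory of smooth operators \cite{Ka}.

\begin{lemma}\label{st}
Let $w_\ini\in L^2(I)$ and $F\in L^2(\R_+;X_k^*)$. The solution $w\in L^2(\R_+;H^1_0)$ of $\pa_tw+\cL_kw=F$, $w(0)=w_\ini$, satisfies
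\[
\int_0^\infty\|w\|_{X_k}^2dt\le C_0\Big(\|w_\ini\|^2+\int_0^\infty\|F\|_{X_k^*}^2dt\Big),
\]
where $C_0$ is an absolute constant.
\end{lemma}
\begin{proof}
By \eqref{accr}, the solution exists, is unique and is continuous in $L^2$. If $w_\ini=0$, we extend $w$ and $F$ by zero to $t<0$ and use Proposition \ref{res} and Plancherel's theorem. The same bound holds for $\cL_k^*$, which is the complex conjugate of $\cL_k$.

Now let $F=0$. Given $G\in L^2_T(X_k^*)$, solve $-\pa_tz+\cL_k^*z=G$ with $z(T)=0$. By \eqref{accr} and the first case,
\[
\|z(0)\|^2\le2\|G\|_{L^2_T(X_k^*)}\|z\|_{L^2_T(X_k)}\lesssim\|G\|_{L^2_T(X_k^*)}^2.
\]
Since $\int_0^T\langle w,G\rangle dt=\langle w_\ini,z(0)\rangle$, we get $\|w\|_{L^2_T(X_k)}\lesssim\|w_\ini\|$ for every $T$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{N}]
\textbf{Step 1.} One wave number.

With $w$ as in Lemma \ref{st}, define
\[
\mathcal V(w_\ini)=\sup_F\int_0^\infty\big(\|w\|_{X_k}^2-2C_0\|F\|_{X_k^*}^2\big)dt.
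\]
The integral is a bounded Hermitian form in $(w_\ini,F)$. By Lemma \ref{st} it is at most $C_0\|w_\ini\|^2-C_0\|F\|^2_{L^2(X_k^*)}$. It is therefore uniformly concave in $F$, and its maximizer is a bounded linear function of $w_\ini$. Hence $\mathcal V(w_\ini)=\langle M_kw_\ini,w_\ini\rangle$ for a self-adjoint operator $M_k\le C_0$. For $F=0$, \eqref{accr} gives $\int_0^\infty\nu\|w\|_\hp^2dt=\frac12\|w_\ini\|^2$. Thus $M_k\ge\frac12$.

Take any force on $[0,t]$ and continue it by the maximizer for $w(t)$. This shows that
\[
\mathcal V(w(t))+\int_0^t\big(\|w\|_{X_k}^2-2C_0\|F\|_{X_k^*}^2\big)dt'\le\mathcal V(w(0)).
\]
Fix $w,z\in H^1_0(I)$. We apply this inequality to the path $w+tz$, whose force is $z+\cL_k(w+tz)$, and differentiate at $t=0$:
\begin{equation}\label{inf}
2\Re\langle z,M_kw\rangle+\|w\|_{X_k}^2\le2C_0\|z+\cL_kw\|_{X_k^*}^2.
\end{equation}
For fixed $\nu$ and $k$, the right side is bounded when $\|w\|_{X_k}\le1$ and $\|z\|_{X_k^*}\le1$. So $M_k$ is bounded on $X_k$, and by density \eqref{inf} holds for all $z\in X_k^*$. We put $z=F-\cL_kw$ and optimize over $F\in X_k^*$. The result is
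\begin{equation}\label{ric}
2\Re\langle\cL_kw,M_kw\rangle\ge\|w\|_{X_k}^2+\frac1{2C_0}\|M_kw\|_{X_k}^2.
\end{equation}

\noindent\textbf{Step 2.} Neighboring wave numbers.

Let $m\ge1$ and $|m/k-1|\le\theta\le\frac12$. The shear term cancels in the difference
\[
\cL_m-\frac mk\cL_k=-\nu\Big(\Delta_m-\frac mk\Delta_k\Big)+2im\big(\Delta_m^{-1}-\Delta_k^{-1}\big).
\]
Expanding in Dirichlet eigenfunctions and using \eqref{interp}, we find
\[
\Big|\Big\langle\Big(\cL_m-\frac mk\cL_k\Big)w,z\Big\rangle\Big|
\lesssim\theta\big(\nu\|w\|_\hp\|z\|_\hp+k\|w\|_\hm\|z\|_\hm\big)\lesssim\theta\|w\|_{X_k}\|z\|_{X_k}.
\]
We take $z=M_kw$ and fix a small absolute $\theta$. By \eqref{ric} and Lemma \ref{basic}(ii),
\begin{equation}\label{ric2}
\Re\langle\cL_mw,M_kw\rangle\ge c\big(\|w\|_{X_m}^2+\|M_kw\|_{X_m}^2\big).
\end{equation}

Let $k_j=(1+\theta)^j$ for $j\ge0$. Define $N_{k_j}=M_{k_j}$, and let $N_k$ be affine in $k$ on each interval $[k_j,k_{j+1}]$. Then \eqref{Na} holds. The left side of \eqref{ric2} is linear in $M_k$ and the right side is convex, so \eqref{Nb} holds as well.
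\end{proof}

\section{Space-time estimates of the boundary layer}\label{S5}

Let $w$ be smooth on $[0,T]\times\bar I$, and assume the no-slip condition $(\Delta_k^{-1}w)'(\pm1)=0$. Since $1-y^2=2d-d^2$, the model problem at each wall is
\begin{equation}\label{airy}
\pa_tW-\nu(\pa_\zeta^2-k^2)W+2ik\zeta W=0\quad(\zeta>0),\qquad W|_{t=0}=0.
\end{equation}
Let $W_\pm\in C_T(L^2(\R_+))\cap L^2_T(H^1(\R_+))$ solve \eqref{airy} with $W_\pm(t,0)=w(t,\pm1)$. They are obtained by lifting the boundary value and using the energy estimate. Fix a smooth $\chi$ equal to $1$ on $[0,\frac14]$ and to $0$ on $[\frac12,\infty)$, and set
\begin{equation}\label{split}
b(t,y)=\sum_\pm(\chi W_\pm)(t,1\mp y),\qquad v=w-b.
\end{equation}
Then $v\in C_T(L^2)\cap L^2_T(H^1_0)$, $\pa_tv\in L^2_T(H^{-1})$ and $v(0)=w(0)$.

\begin{proposition}\label{bl}
Let $\nu$ be small, $\psi_b=\Delta_k^{-1}b$ and $G=k^{-1/2}\|v\|_{L^\infty_T(L^2)}$. Then, for an absolute $c>0$,
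\begin{subequations}
\begin{gather}
\label{bla}d|b|+d|\psi_b''|+e^{ckd}|\nabla_k\psi_b|\lesssim G\qquad\text{on }[0,T]\times I,\\
\label{blb}k\|d\,b\|_{L^2_T(L^2)}\les\|v\|_{L^2_T(X_k)},\\
\label{blc}\|(\pa_t+\cL_k)b\|_{L^2_T(X_k^*)}\lesssim\nu^{1/24}\|v\|_{L^2_T(X_k)}.
\end{gather}
\end{subequations}
\end{proposition}

The proof uses the next lemma, which is proved in Appendix \ref{SA}. Put
\[
\ell=\min\big((\nu/k)^{1/3},k^{-1}\big).
\]

\begin{lemma}\label{kernel}
Let $W$ solve \eqref{airy} with a smooth boundary value, and let $g(t)=\int_0^\infty e^{-k\zeta}W(t,\zeta)\,d\zeta$. Then $W=-\pa_\zeta\Pi$ for a function $\Pi$ such that, for $p\in\{2,\infty\}$ and $\zeta>0$,
\[
\|\Pi(\cdot,\zeta)\|_{L^p_T}+\zeta\|W(\cdot,\zeta)\|_{L^p_T}\lesssim e^{-c\zeta/\ell}\|g\|_{L^p_T}.
\]
\end{lemma}

\begin{proof}[Proof of Proposition \ref{bl}]
\textbf{Step 1.} The amplitudes.

Let $g=(g_+,g_-)$ correspond to $(W_+,W_-)$, and let $\phi=\Delta_k^{-1}v$. Put $h_\pm=\sinh(k(1\pm y))/\sinh2k$. Then $\int_Iwh_\pm dy=0$ and $\int_Ivh_\pm dy=\pm\phi'(\pm1)$. Uniformly in $k\ge1$ and $\zeta>0$,
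\[
\big|\chi(\zeta)h_+(1-\zeta)-e^{-k\zeta}\big|+\big|\chi(\zeta)h_+(\zeta-1)\big|\lesssim\zeta,
\]
and symmetrically for $h_-$. Hence
\[
\big|g_\pm\pm\phi'(\pm1)\big|\lesssim\int_0^\infty\zeta\big(|W_+|+|W_-|\big)d\zeta.
\]
By Lemma \ref{kernel}, the $L^p_T$ norm of the right side is at most $C\ell\|g\|_{L^p_T}$. Since $\ell\le\nu^{1/3}$, this term is absorbed, and $\|g\|_{L^p_T}\lesssim\sum_\pm\|\phi'(\pm1)\|_{L^p_T}$.

From $\|h_\pm\|\lesssim k^{-1/2}$ we get $\|g\|_{L^\infty_T}\lesssim G$. For $p=2$ we apply the trace inequality to $\phi'$ on an interval of length $r=\nu^{1/4}k^{-1/2}\le\frac12$. As $S_k\ge\frac12$ there and $\|\phi'''\|\lesssim\|v\|_\hp$,
\[
|\phi'(\pm1)|^2\lesssim r^{-1}\|\phi'\|_{L^2(d\le r)}^2+r^3\|\phi'''\|^2\lesssim r^{-1}k^{-2}\|v\|_{X_k}^2.
\]
Now $\ell/r\le\min(1,(\nu k^2)^{1/12})$. So Lemma \ref{kernel} gives, for $j\in\{0,2\}$,
\begin{equation}\label{mom}
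k\|\zeta^{1+j}W_\pm\|_{L^2_T(L^2(\R_+))}\lesssim k\ell^{j+\frac12}\|g\|_{L^2_T}
\lesssim\ell^j\min\big(1,(\nu k^2)^{1/24}\big)\|v\|_{L^2_T(X_k)}.
\end{equation}
This contains \eqref{blb}.

\smallskip\noindent\textbf{Step 2.} Pointwise bounds.

Lemma \ref{kernel} gives $d|b|\lesssim G$. Since $\chi W=-\pa_\zeta(\chi\Pi)+\chi'\Pi$, it also gives $b=p_1'+p_2$ with $|p_1|+|p_2|\lesssim Ge^{-ckd}$. We may assume $c\le\frac12$. The Green function $\mathcal G$ of $\Delta_k$ vanishes at the walls. Off the diagonal it satisfies $|\pa_y^i\pa_{y'}^j\mathcal G|\lesssim k^{i+j-1}e^{-k|y-y'|}$ for $i,j\le1$. After an integration by parts,
\[
|\nabla_k\psi_b(y)|\lesssim|p_1(y)|+k\int_Ie^{-k|y-y'|}\big(|p_1|+|p_2|\big)dy'\lesssim Ge^{-ckd}.
\]
Finally $\psi_b''=b+k^2\psi_b$, and \eqref{bla} follows.

\smallskip\noindent\textbf{Step 3.} The remainder.

By \eqref{airy},
\[
(\pa_t+\cL_k)b=-ikd^2b+2ik\psi_b-\nu\sum_\pm\big(2\pa_\zeta(\chi'W_\pm)-\chi''W_\pm\big)\big|_{\zeta=1\mp y}.
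\]
By \eqref{elem} and Lemma \ref{basic}(iii), the $X_k^*$ norms of the three terms are bounded by constants times
\[
\nu^{-1/2}k\|d^3b\|,\qquad k^{1/2}\|\psi_b\|_\hp\lesssim k^{1/2}\|d\,b\|,\qquad\nu^{1/2}\sum_\pm\|\zeta W_\pm\|_{L^2(\R_+)}.
\]
By \eqref{mom}, their $L^2_T$ norms are at most $C\|v\|_{L^2_T(X_k)}$ times $\nu^{1/6}$, $\nu^{1/24}$ and $\nu^{1/2}$, respectively. This proves \eqref{blc}.
\end{proof}

\section{Proof of Theorem \ref{thm1} and Theorem \ref{thm2}}\label{S6}

The strong solution is global, continuous in $H^2$, and smooth for $t>0$. We may start at a time $t_0>0$ and let $t_0\to0$ at the end. So we assume that $u$ is smooth up to $t=0$. In the slip case $\int_\Omega u^1$ is conserved, and we make it zero by a Galilean transformation. In both cases $\|\hat u^1_0\|_{L^\infty}\lesssim\|\hat\omega_0\|$.

Let $\sigma=c_0\nu^{1/2}$. For $k\ne0$ put $(w_k,u_k)=e^{\sigma t}(\hat\omega_k,\hat u_k)$, and split $w_k=v_k+b_k$ as in \eqref{split}. In the slip case take $b_k=0$. For $k=0$ put $w_0=v_0=\hat\omega_0$, $b_0=0$ and $u_0=\hat u_0$. Define $\cE_0(T)=\|v_0\|_{L^\infty_T(L^2)}$ and
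\[
\cE(T)^2=\sup_{t\le T}\sum_{k\ne0}|k|^{2s}\|v_k(t)\|^2+\sum_{k\ne0}|k|^{2s-1}\|v_k\|_{L^\infty_T(L^2)}^2+\sum_{k\ne0}|k|^{2s}\|v_k\|_{L^2_T(X_k)}^2.
\]
The boundary values of $w_k$ and their time derivatives decay rapidly in $k$, and hence so do the energy norms of $b_k$. Therefore $\cE$ is finite and continuous in $T$, and $\cE(0)\lesssim\cM$.

For $t\le T$ let $A_0=\|v_0(t)\|$ and $B_0=0$. For $k\ne0$ let
\[
A_k(t)=\|v_k(t)\|+|k|^{-1/2}\|v_k\|_{L^\infty_T(L^2)},\qquad B_k(t)=\|v_k(t)\|_{X_k}+|k|\,\|d\,b_k(t)\|.
\]
Let $\ell^2_s$ be the space $\ell^2(\Z)$ with weight $(1+|k|)^s$. Since $s>\frac12$, it embeds in $\ell^1$ and is an algebra under convolution. By \eqref{blb},
\begin{equation}\label{AB}
\|A\|_{L^\infty_T(\ell^2_s)}\lesssim\cE_0+\cE,\qquad\|B\|_{L^2_T(\ell^2_s)}\lesssim\cE.
\end{equation}

We now single out the transport along the center line. Put
\[
a_l(t)=\hat u^1_l(t,0),\qquad\Sigma=\big\{(k,m):km>0,\ \tfrac12\le k/m\le2\big\},\qquad
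\Gamma_k=ik\sum_{m:\,(k,m)\in\Sigma}a_{k-m}v_m.
\]
For $k\ne0$, equation \eqref{eqk} becomes
\begin{equation}\label{eqv}
\pa_tv_k+\cL_kv_k=R_k-F_k-\Gamma_k,
\end{equation}
where
\[
R_k=\sigma w_k-(\pa_t+\cL_k)b_k,\qquad
F_k=e^{\sigma t}\sum_{l+m=k}\big(ik\,\hat u^1_l\hat\omega_m+\pa_y(\hat u^2_l\hat\omega_m)\big)-\Gamma_k.
\]

\begin{lemma}\label{F}
For $l\ne0$ and all $m$ we have $\|u^2_lw_m\|\lesssim B_lA_m$. For $k\ne0$,
\[
\|F_k\|_\hm\lesssim\sum_{l+m=k}A_lB_m.
\]
\end{lemma}
\begin{proof}
Let $l\ne0$. By \eqref{elem} and \eqref{interp}, $\|w_l\|_{Z_l}\lesssim B_l$. We have $S_l\ge|l|^{-1}$ everywhere and $S_l\ge\frac12$ where $d\le\frac12$. With Hardy's inequality this gives
\begin{equation}\label{uB}
|l|^{1/2}\|u_l\|+\|u_l^2\|_{L^\infty}+|l|\,\|u^1_l\|_{L^2(d\le1/2)}+\|u^2_l/d\|_{L^2(d\le1/2)}\lesssim B_l.
\end{equation}
Write $\phi_l=\Delta_l^{-1}v_l$. Then $|l|^{1/2}\|\nabla_l\phi_l\|_{L^\infty}+\|\phi_l''\|\lesssim\|v_l\|$. Let $\tilde u_l=u^1_l-u^1_l|_{y=0}$. Using \eqref{bla}, we obtain for all $l$, including $l=0$,
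\begin{equation}\label{uA}
\|u_l\|_{L^\infty}+(1+|l|)^{1/2}|a_l|\lesssim A_l,\qquad|\tilde u_l|\lesssim|y|^{1/2}A_l,\qquad|\tilde u_l'|\le f_l+CA_l/d,
\end{equation}
for some function $f_l$ with $\|f_l\|\lesssim A_l$.

The layer $b_m$ is supported in $\{d\le\frac12\}$, and $d|b_m|\lesssim A_m$. So \eqref{uB} gives
\[
\|u_l^2w_m\|\le\|u^2_l\|_{L^\infty}\|v_m\|+\|u^2_l/d\|_{L^2(d\le1/2)}\|d\,b_m\|_{L^\infty}\lesssim B_lA_m.
\]
Up to factors equal to $1$ or $e^{-\sigma t}$, $F_k$ is the sum over $l+m=k$ of the following terms.

(1) The term $\pa_y(u^2_lw_m)$. Its $\hm$ norm is at most $\|u^2_lw_m\|$.

(2) The term $ik\,u^1_lb_m$. By \eqref{elem} and $|k|\le|l|+|m|$, its $\hm$ norm is at most a constant times
\[
|l|\,\|u^1_l\|_{L^2(d\le1/2)}\|d\,b_m\|_{L^\infty}+\|u^1_l\|_{L^\infty}|m|\,\|d\,b_m\|\lesssim B_lA_m+A_lB_m.
\]

(3) The term $ik\,u^1_lv_m$, if $(k,m)\notin\Sigma$. Here $|l|\ge|k|/2$. By \eqref{elem} and \eqref{uB}, its $\hm$ norm is at most $C|k|^{1/2}\|u^1_l\|\|v_m\|\lesssim B_lA_m$.

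(4) The term $ik\,\tilde u_lv_m$, if $(k,m)\in\Sigma$. Here the factor $|y|^{1/2}$ in \eqref{uA} matches the weight $S_m^{1/2}$. For $\varphi\in H^1_0(I)$,
\[
\|S_m^{-1/2}\nabla_m(\tilde u_l\varphi)\|\lesssim A_l\big(\|\nabla_m\varphi\|+|m|^{1/2}\|\varphi\|_{L^\infty}+\|\varphi/d\|\big)\lesssim A_l\|\varphi\|_\hp.
\]
Since $v_m=\Delta_m\phi_m$ and $|k|\approx|m|$,
\[
|k|\,\Big|\int_I\tilde u_lv_m\varphi\,dy\Big|\le|k|\,\|S_m^{1/2}\nabla_m\phi_m\|\,\|S_m^{-1/2}\nabla_m(\tilde u_l\varphi)\|\lesssim A_lB_m\|\varphi\|_\hp.\qedhere
\]
\end{proof}

\begin{lemma}\label{doppler}
Let $\gamma_k=2\Re\langle\Gamma_k,N_kv_k\rangle$. Then
\[
\Big|\sum_{k\ne0}|k|^{2s}\gamma_k\Big|+\sum_{k\ne0}|k|^{2s-1}|\gamma_k|\lesssim\nu^{-1/2}\|A\|_{\ell^1}\|B\|_{\ell^2_s}^2.
\]
\end{lemma}
\begin{proof}
The set $\Sigma$ is symmetric, $\bar a_l=a_{-l}$, and $N_k$ is self-adjoint. Exchanging $k$ and $m$ in the complex conjugate of the sum gives
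\[
\sum_{k\ne0}|k|^{2s}\gamma_k=\sum_{(k,m)\in\Sigma}ia_{k-m}\big\langle\big(k|k|^{2s}N_k-m|m|^{2s}N_m\big)v_m,v_k\big\rangle.
\]
By \eqref{Na}, the operator in parentheses has norm at most $C|k-m|\,|km|^s$. So both sums in the lemma are bounded by a constant times
\[
\sum_{(k,m)\in\Sigma}(1+|k-m|)\,|a_{k-m}|\,|km|^s\|v_m\|\|v_k\|.
\]
On $\Sigma$, \eqref{uA} gives $(1+|k-m|)|a_{k-m}|\lesssim|km|^{1/4}A_{k-m}$. By \eqref{interp}, $|k|^{1/4}\|v_k\|\le\nu^{-1/4}B_k$. Young's inequality finishes the proof.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm1}}]
By \eqref{interp}, $\|\sigma v_k\|_{X_k^*}\le c_0\|v_k\|_{X_k}$. By \eqref{elem}, $\|\sigma b_k\|_{X_k^*}\lesssim c_0\|d\,b_k\|$. With Proposition \ref{bl} we get
\[
\|R_k\|_{L^2_T(X_k^*)}\lesssim(c_0+\nu^{1/24})\|v_k\|_{L^2_T(X_k)}.
\]
We pair \eqref{eqv} with $N_kv_k\in L^2_T(H^1_0)$. By \eqref{Nb} and Young's inequality,
\begin{equation}\label{en}
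\frac d{dt}\langle N_kv_k,v_k\rangle+c\|v_k\|_{X_k}^2\le C\|R_k\|_{X_k^*}^2+C\nu^{-1}\|F_k\|_\hm^2-\gamma_k.
\end{equation}
To bound the first and third terms of $\cE^2$, we multiply \eqref{en} by $|k|^{2s}$, sum in $k$ and integrate in time. For the second term, we integrate first, take the supremum in time, and then sum with the weight $|k|^{2s-1}$. Put $\vartheta=\nu^{-1/2}(\cE_0+\cE)$. Lemmas \ref{F} and \ref{doppler}, with \eqref{Na} and \eqref{AB}, yield
\begin{equation}\label{boot}
\cE^2\le C\cM^2+C\big(c_0^2+\nu^{1/12}+\vartheta+\vartheta^2\big)\cE^2.
\end{equation}

For the zero mode we pair \eqref{eq0} with $-\pa_y^2\hat u^1_0$. The function $\hat\omega_0$ has mean zero in the no-slip case and vanishes at the walls in the slip case. In both cases $\|\pa_y\hat\omega_0\|^2\ge2\|\hat\omega_0\|^2$. By Lemma \ref{F},
\[
\frac d{dt}\|\hat\omega_0\|^2+2\nu\|\hat\omega_0\|^2\le C\nu^{-1}e^{-4\sigma t}\Big(\sum_{l\ne0}B_lA_{-l}\Big)^2.
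\]
If $\nu\le2\sigma$, it follows that
\begin{equation}\label{boot0}
e^{\nu t}\|\hat\omega_0(t)\|\le\|\hat\omega_0(0)\|+C\nu^{-1/2}\cE^2\qquad\text{for }t\le T.
\end{equation}

Choose $c_0$, then $\nu_0$ and a number $\vartheta_0$, so small that $\nu\le2\sigma$ and the last term in \eqref{boot} is at most $\frac12\cE^2$ whenever $\vartheta\le\vartheta_0$. As long as $\vartheta(T)\le\vartheta_0$, we have $\cE\lesssim\cM$. Then \eqref{small} and \eqref{boot0} give $\vartheta(T)\le C\epsilon_0$. For small $\epsilon_0$, continuity in $T$ implies $\cE(T)\lesssim\cM$ for all $T$.

Now \eqref{mainc} is \eqref{boot0}. Estimate \eqref{mainb} follows from $\|w_k\|_{Z_k}\lesssim B_k$ and \eqref{AB}. Estimate \eqref{maina} follows from $\|u_k\|_{L^\infty}+\|d\,w_k\|\lesssim A_k$ and $\sum_{k\ne0}|k|^{2s}A_k^2\lesssim\cE^2$. In the slip case $w_k=v_k$, so the factor $d$ is not needed.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm2}}]
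Choose $n\in\pi\mathbb N$ with $1\le\nu n^2\le4$. Let $e(y)=\sin ny$ in the no-slip case and $e(y)=\cos ny$ in the slip case. Put
\[
\bar u=\frac\epsilon{20}\,\nu^{1/2}e^{-\nu n^2t}e(y),\qquad U=1-y^2+\bar u.
\]
Then $(U,0)$ is an exact solution, with $\|\pa_y\bar u(0)\|_{L^2(\Omega)}\le\epsilon/2$ and $\|U\|_{W^{1,\infty}}\lesssim1$.

Fix a real $\psi_\ini\in C_c^\infty(I)$ equal to $1$ on $[-\frac12,\frac12]$. Let $\psi(t,y)e^{ix}$ be the stream function that solves the equations linearized at $(U,0)$, with the given boundary condition and $\psi(0)=\psi_\ini$. Then $w=\Delta_1\psi$ satisfies
\begin{equation}\label{lin}
\pa_tw-\nu\Delta_1w+iUw+2i\psi=i(\pa_y^2\bar u)\psi.
\end{equation}
The difference between the linearized velocity and its initial value solves the same linear system, with a force bounded in $L^2$ uniformly in $\nu$ and $\epsilon$. The kinetic energy estimate therefore gives
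\[
\|\psi(t)-\psi_\ini\|_{L^\infty}\lesssim\|\psi(t)-\psi_\ini\|_{H^1}\lesssim t\qquad\text{for }t\le1.
\]
So there is an absolute $t_1\in(0,1]$ such that $\Re\psi\ge\frac12$ on $[0,t_1]\times[-\frac12,\frac12]$.

Fix a nonzero $\theta\in C_c^\infty(-\frac12,\frac12)$ with $\theta\ge0$. We multiply \eqref{lin} by $\theta e$ and integrate over $[0,t_1]\times I$. Since $\nu n^2\le4$ and $\|\psi\|\lesssim\|d\,w\|$, the left side is at most $C\sup_{t\le t_1}\|d\,w(t)\|$ in modulus. The right side has modulus at least
\[
\frac\epsilon{40}\,\nu^{-1/2}\,t_1e^{-4t_1}\int_I\theta(y)e(y)^2dy\gtrsim\epsilon\nu^{-1/2}.
\]
Hence $\sup_{t\le1}\|d\,w(t)\|\gtrsim\epsilon\nu^{-1/2}$.

Finally take $u_\ini=(\bar u(0),0)+\alpha\Re\big[(\psi_\ini',-i\psi_\ini)e^{ix}\big]$, so that $\cM\approx\alpha$. For fixed $\nu$, the strong solution in $C([0,1];H^1)$ depends differentiably on its datum. Thus $\alpha^{-1}\omega_{\neq}\to\Re(we^{ix})$ in $C([0,1];L^2)$ as $\alpha\downarrow0$. Any sufficiently small $\alpha$ gives the required datum.
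\end{proof}

\appendix
\section{Basic properties of the Airy layer}\label{SA}

Let $\operatorname{Ai}$ be the Airy function, and put
\[
\mathcal A(z)=\int_{e^{i\pi/6}z}^\infty\operatorname{Ai}(t)\,dt,\qquad m(z)=-\frac{\mathcal A'(z)}{\mathcal A(z)},\qquad\langle z\rangle=1+|z|.
\]
We quote the following fact. It goes back to Wasow \cite{Wa} and Romanov \cite{Ro}, and is stated in the appendix of \cite{CLWZ}, where $\mathcal A$ is called $A_0$.

\begin{lemma}\label{wasow}
In the half-plane $\Im z\le0$, the function $\mathcal A$ has no zeros and $\Re m(z)\ge\frac13$.
\end{lemma}

The classical Airy asymptotics give $m(z)=e^{i\pi/6}(e^{i\pi/6}z)^{1/2}(1+o(1))$ as $|z|\to\infty$, uniformly for $|\arg(e^{i\pi/6}z)|\le\frac{11\pi}{12}$. For $\Im z\le0$, the leading term has argument in $[-\frac\pi4,\frac\pi4]$. Lemma \ref{wasow} and Cauchy's estimate therefore imply
\begin{equation}\label{m}
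\Re m(z)\gtrsim\langle z\rangle^{1/2},\qquad|m(z)|+\langle z\rangle|m'(z)|\lesssim\langle z\rangle^{1/2}\qquad\text{for }\Im z\le0.
\end{equation}

\begin{lemma}\label{wiener}
Let $f\in C^1(\R)$ tend to $0$ at $\pm\infty$ and satisfy $|f'(\xi)|\le M|\xi|^{-1/2}\langle\xi\rangle^{-1}$. Then $f$ is the Fourier transform of a function with $L^1$ norm at most $CM$.
\end{lemma}
\begin{proof}
Let $h$ be the inverse Fourier transform of $f'$. Since $\int f'=0$, we have $|h(t)|\lesssim\int|f'|\min(1,|t\xi|)\,d\xi\lesssim M|t|^{1/2}$. By the Hausdorff--Young inequality, $\|h\|_{L^3}\lesssim\|f'\|_{L^{3/2}}\lesssim M$. So $ih(t)/t$ has $L^1$ norm at most $CM$. Its Fourier transform has derivative $f'$ and vanishes at infinity, so it equals $f$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{kernel}]
Extend the boundary value to a smooth function of compact support in $[0,\infty)$. Then $W$ decays exponentially in time in $L^2(\R_+)$. Let
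\[
\delta=\Big(\frac\nu{2k}\Big)^{1/3},\qquad Y=\frac\zeta\delta,\qquad\kappa=k\delta,
\]
so that $\ell\approx\delta/(1+\kappa)$. We take the Laplace transform in the variable $\nu t/\delta^2$. Denote it by a tilde, and let $\lambda$, with $\Re\lambda\ge0$, be the dual variable. Then \eqref{airy} reads
\[
\pa_Y^2\widetilde W=i(Y+z)\widetilde W,\qquad z=-i(\lambda+\kappa^2).
\]
Here $\Im z\le0$ and $|z|\ge\kappa^2$. The square integrable solutions are the multiples of $\operatorname{Ai}(e^{i\pi/6}(Y+z))$, that is, of $\pa_Y\Psi$, where
\[
\Psi(z,Y)=\frac{\mathcal A(z+Y)}{\mathcal A(z)}=\exp\Big(-\int_0^Ym(z+Y')\,dY'\Big).
\]
Set
\[
D(z)=-\int_0^\infty e^{-\kappa Y}\pa_Y\Psi\,dY=1-\kappa\int_0^\infty e^{-\kappa Y}\Psi\,dY.
\]

We have the elementary bounds
\[
\int_0^Y\langle z+Y'\rangle^{1/2}dY'\gtrsim Y\langle z\rangle^{1/2},\qquad\int_0^Y\langle z+Y'\rangle^{-1/2}dY'\lesssim Y\langle z\rangle^{-1/2},
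\]
and $\langle z+Y\rangle^{\pm1}\le\langle z\rangle^{\pm1}\langle Y\rangle$. Also $\pa_z\Psi=(m(z)-m(z+Y))\Psi$ and $\pa_Y\Psi=-m(z+Y)\Psi$. So \eqref{m} gives, for $f=\Psi$ and for $f=Y\pa_Y\Psi$,
\begin{equation}\label{Psi}
|\Psi|\le e^{-c\langle z\rangle^{1/2}Y},\qquad|f|\lesssim e^{-c\langle z\rangle^{1/2}Y},\qquad|\pa_zf|\lesssim Y\langle z\rangle^{-1/2}e^{-c\langle z\rangle^{1/2}Y}.
\end{equation}
Since $\kappa\le\langle z\rangle^{1/2}$, it follows that
\begin{equation}\label{D}
|1-D|\le\frac\kappa{\kappa+c\langle z\rangle^{1/2}}\le\frac1{1+c},\qquad|D'|\lesssim\kappa\langle z\rangle^{-3/2}.
\end{equation}
In particular $|D|\gtrsim1$. The definition of $g$ now gives $\zeta\widetilde W=-D^{-1}(Y\pa_Y\Psi)\,\tilde g$. We define $\Pi$ by $\widetilde\Pi=D^{-1}\Psi\,\tilde g$, so that $W=-\pa_\zeta\Pi$.

On the line $\lambda=i\tau$ we have $z=\tau-i\kappa^2$. In the variable $\xi=Y^2\tau$, \eqref{Psi} gives
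\[
|\pa_\xi f|\lesssim e^{-c(1+\kappa)Y}|\xi|^{-1/2}e^{-c|\xi|^{1/2}},
\]
with a smaller $c$. In the variable $\xi=\tau/(1+\kappa^2)$, \eqref{D} gives $|\pa_\xi D^{-1}|\lesssim\langle\xi\rangle^{-3/2}$ and $D^{-1}\to1$ at infinity. A dilation of a multiplier does not change the $L^1$ norm of its kernel. By Lemma \ref{wiener}, the multipliers $D^{-1}f=f+(D^{-1}-1)f$ therefore have kernels with $L^1$ norm at most $Ce^{-c(1+\kappa)Y}$.

These multipliers are bounded and holomorphic for $\Re\lambda>0$, and continuous up to the axis. Hence their kernels vanish for negative times, and Young's inequality on $(0,T)$ proves the lemma.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BGM} J. Bedrossian, P. Germain and N. Masmoudi, Stability of the Couette flow at high Reynolds numbers in two dimensions and three dimensions, Bull. Amer. Math. Soc. 56 (2019).
\bibitem{BHIW} J. Bedrossian, S. He, S. Iyer and F. Wang, Stability threshold of nearly-Couette shear flows with Navier boundary conditions in 2D, Comm. Math. Phys. 406 (2025).
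\bibitem{CLSZ} Q. Chen, H. Li, S. Shen and Z. Zhang, Asymptotic stability of the symmetric flow via inviscid damping and enhanced dissipation, preprint (2025).
\bibitem{CLWZ} Q. Chen, T. Li, D. Wei and Z. Zhang, Transition threshold for the 2-D Couette flow in a finite channel, Arch. Ration. Mech. Anal. 238 (2020), 125--183.
\bibitem{XC} X. Chen, Stability thresholds for the two-dimensional plane Poiseuille flow, arXiv:2612.05218.
\bibitem{CEW} M. Coti Zelati, T. M. Elgindi and K. Widmayer, Enhanced dissipation in the Navier--Stokes equations near the Poiseuille flow, Comm. Math. Phys. 378 (2020).
\bibitem{DZ} A. Del Zotto, Enhanced dissipation and transition threshold for the Poiseuille flow in a periodic strip, SIAM J. Math. Anal. 55 (2023).
\bibitem{DL1} S. Ding and Z. Lin, Enhanced dissipation and transition threshold for the 2-D plane Poiseuille flow via resolvent estimate, J. Differential Equations 332 (2022).
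\bibitem{DL2} S. Ding and Z. Lin, Stability for the 2-D plane Poiseuille flow in finite channel (2025).
\bibitem{GGN} E. Grenier, Y. Guo and T. Nguyen, Spectral instability of symmetric shear flows in a two-dimensional channel, arXiv:1402.1395.
\bibitem{Ka} T. Kato, Wave operators and similarity for some non-selfadjoint operators, Math. Ann. 162 (1966).
\bibitem{LMZ} H. Li, N. Masmoudi and W. Zhao, A dynamical approach to the study of instability near Couette flow, Comm. Pure Appl. Math. 77 (2024).
\bibitem{LZZ} T. Li, P. Zhang and Y. Zhang, Nonlinear asymptotic stability of 2D Taylor-Couette flow in the exterior disk, arXiv:2503.20253.
\bibitem{LSZ} Z. Li, S. Shen and Z. Zhang, Asymptotic stability threshold of the 2-D monotone shear flow with no-slip boundary condition, arXiv:2603.01797.
\bibitem{Ro} V. A. Romanov, Stability of plane-parallel Couette flow, Funct. Anal. Appl. 7 (1973).
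\bibitem{Wa} W. Wasow, On small disturbances of plane Couette flow, J. Res. Nat. Bur. Standards 51 (1953).
\bibitem{Wi} J. C. Willems, Dissipative dynamical systems, Parts I and II, Arch. Ration. Mech. Anal. 45 (1972).
\bibitem{NZ} N. Zhang, Nonlinear stability of two-dimensional Poiseuille flow via a dilation multiplier, arXiv:2611.28750.
\end{thebibliography}

\end{document}
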